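\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\CE{\mathrm{CE}}
\def\PP{\mathcal P}\def\FF{\mathcal F}\def\CC{\mathcal C}\def\JJ{\mathcal J}
\def\bP{\mathbb P}\def\bE{\mathbb E}\def\bQ{\mathbb Q}\def\bW{\mathbb W}
\def\Cov{\operatorname{Cov}}

\begin{document}

\title[An optimal parameter ASIP]{An optimal parameter ASIP for almost every quadratic map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_a(x)=ax(1-x)$, $c=1/2$, and let $\varphi$ be H\"older. For a Collet--Eckmann (CE) parameter $a$, write $\mu_a$ for the acim of $T_a$ and $\sigma_a^2$ for the asymptotic variance of $\varphi$. We show that, if $a$ is drawn from any absolutely continuous probability measure on the set of all CE parameters, then there is a Brownian motion $W$ such that, almost surely,
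$\sum_{j=1}^n\varphi(T_a^j(c))=n\int\varphi\,d\mu_a+\sigma_aW(n)+O(\log n)$.
Where $\sigma_a\neq0$, the error cannot be reduced to $o(\log n)$. Aspenberg, Baladi and Persson had obtained the error $O(n^\gamma)$, $\gamma>2/5$, on Cantor sets near mixing Misiurewicz parameters. We combine an almost measure preserving passage from parameter to phase space with a Koml\'os--Major--Tusn\'ady theorem for martingales. The latter also gives the error $O(\log n)$ for Young towers with exponential tails, as conjectured by Cuny, Dedecker, Korepanov and Merlev\`ede.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}
Random variables $\xi_1,\xi_2,\ldots$ obey the \emph{almost sure invariance principle (ASIP) with error $O(r_n)$} if their joint law can be realised together with a standard Brownian motion $W$, in such a way that
\[
\sum_{i=1}^n\xi_i=W(n)+O(r_n)\qquad\text{almost surely.}
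\]
The implied constant is random. Any error $O(n^\gamma)$ with $\gamma<1/2$ yields the central limit theorem (CLT), its functional version, and the law of the iterated logarithm (LIL). For normalised i.i.d.\ variables with an exponential moment, Koml\'os, Major and Tusn\'ady \cite{KMT} obtained the error $O(\log n)$.

We study the maps
\[
T_a(x)=ax(1-x)\,,\qquad x\in I=[0,1]\,,\quad a\in(2,4)\,,
\]
and the orbit $c_j(a)=T_a^j(c)$ of the critical point $c=1/2$. Let $\CE$ be the set of \emph{Collet--Eckmann} parameters, those for which $|(T_a^n)'(c_1(a))|$ grows exponentially. For $a\in\CE$ there is a unique absolutely continuous invariant probability measure (acim) $\mu_a$. Given a H\"older function $\varphi\colon I\to\mathbb R$, put
\[
\tilde\varphi_a=\varphi-\int\varphi\,d\mu_a\,,\qquad
\sigma_a^2=\lim_{n\to\infty}\frac1n\int\Bigl(\sum_{j<n}\tilde\varphi_a\circ T_a^j\Bigr)^2d\mu_a\,,\quad\sigma_a\ge0\,.
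\]
The limit exists (see Theorem~\ref{t.tower}), and for mixing maps it is the usual sum of correlations. We are interested in the sums
\[
S_n(a)=\sum_{j=1}^n\tilde\varphi_a(c_j(a))
\]
as random variables on the parameter space.

In phase space, that is, for a fixed CE map and a random initial point, the ASIP is due to Melbourne and Nicol \cite{MN}. Korepanov \cite{Ko2} lowered the error to $o(n^\epsilon)$, using \cite{BLW}. Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} reached $O((\log n)^2)$ for all nonuniformly expanding maps with exponential tails. They conjectured that $O(\log n)$ holds, as it does for bounded functionals of geometrically ergodic Markov chains \cite{MR}. Their conjecture includes the case of the doubling map.

In parameter space, Avila and Moreira \cite{AM2} proved that $S_n(a)=o(n)$ for almost every $a\in\CE$. Schnellmann \cite{Sch} obtained an ASIP for transversal families of piecewise expanding maps. The closest result to ours is that of Aspenberg, Baladi and Persson \cite{ABP}. Near each Misiurewicz parameter $a_*$ in a range $(a_{\mathrm{mix}},4)$ where CE maps are mixing, they construct a Cantor set of positive measure. If $\sigma_{a_*}\ne0$, they prove the ASIP for $S_n/\sigma_a$ on the part of this set close to $a_*$, with error $O(n^\gamma)$ for every $\gamma>2/5$. They single out the passage to a larger parameter set as the main improvement to be sought, with a view to extending the work of de Lima and Smania \cite{DLS}. They also report work in progress by Gao and Shen on the LIL for almost every mixing CE parameter.

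\subsection{Statement of the ASIP (Theorem~\ref{t.main})}

\begin{theorem}[Main Theorem: ASIP with Logarithmic Error]\label{t.main}
Let $\varphi$ be H\"older continuous, and let $\nu$ be a probability measure on $\CE$ which is absolutely continuous with respect to Lebesgue measure. There is a probability space carrying a parameter $a$ with law $\nu$ and a standard Brownian motion $W$ such that
\begin{equation}\label{e.main}
S_n(a)=\sigma_aW(n)+O(\log n)\qquad\text{almost surely.}
\end{equation}
Conversely, for every joint realisation of $a$ and $W$, almost surely on $\{\sigma_a>0\}$,
\begin{equation}\label{e.lower}
\limsup_{n\to\infty}\frac{|S_n(a)-\sigma_aW(n)|}{\log n}\ge\frac{\sigma_a^2}{4\sup|\tilde\varphi_a|}\,.
\end{equation}
\end{theorem}

In particular, $S_n/\sigma_a$ obeys the ASIP with error $O(\log n)$, hence the functional CLT, for normalised Lebesgue measure on any subset of $\{a\in\CE\mid\sigma_a>0\}$ of positive measure. This contains the theorem of \cite{ABP}, and it applies to the denser parameter sets of Tsujii \cite{Ts1} discussed there. It also follows that
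\[
\limsup_{n\to\infty}\frac{S_n(a)}{\sqrt{2n\log\log n}}=\sigma_a\qquad\text{for almost every }a\in\CE\,.
\]
Renormalisable maps are allowed. By \cite{AM1}, almost every parameter outside $\CE$ has a hyperbolic attracting cycle, and then the centred sums are bounded. So Theorem~\ref{t.main} completes the description for almost every quadratic map. We do not treat other families, nor the application to response problems.

By \eqref{e.lower}, the order $\log n$ is optimal. To reach it, we first have to reach it in phase space. The terminology in the next statement is recalled in Section~\ref{ss.towers}.

\begin{theorem}[Logarithmic Error on Towers]\label{t.tower}
Let $(\Delta,f,\mu_\Delta)$ be a Young tower with exponential tails, not necessarily mixing. Let $\phi\in\CC_\beta(\Delta)$ have mean zero, and put $\phi_n=\sum_{j<n}\phi\circ f^j$. Then $\sigma^2=\lim n^{-1}\int\phi_n^2\,d\mu_\Delta$ exists, and the following hold on suitable extensions of $(\Delta,\mu_\Delta)$.

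\noindent{\rm(i)} There is $C$ such that, for each $N\ge2$, some Brownian motion $W$ satisfies
\[
\bP\Bigl(\max_{n\le N}|\phi_n-\sigma W(n)|>C\log N\Bigr)\le C/N\,.
\]
{\rm(ii)} Some Brownian motion $W$ satisfies $\phi_n=\sigma W(n)+O(\log n)$ almost surely.
\end{theorem}

H\"older observables of the maps considered in \cite{CDKM} lift to $\CC_\beta(\Delta)$, so (ii) proves the conjecture made there.

\subsection{Structure of the Text}
Section~\ref{s.bounds} covers almost all of $\CE$ by countably many sets on which the relevant constants are uniform. We need no information on the size or shape of these sets. This is why neither parameter exclusion nor the response theory of \cite{BBS} is required.

In Section~\ref{s.switch} we replace the critical orbit, between times $t$ and $t^2$, by an orbit of one fixed map. Such a switch is the basic idea of \cite{Sch,ABP}, where it is performed over a time range $[t,(1+\eta)t]$. See also the phase--parameter relation of \cite{AM1}. Our switch is by shadowing, and it almost preserves Lebesgue measure.

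Section~\ref{s.mart} proves a logarithmic embedding theorem for martingales and deduces Theorem~\ref{t.tower}. We replace increments one at a time in the presence of a Gaussian buffer, as in Lindeberg's method and in Bolthausen's work \cite{Bo}. Each replacement is realised on the whole future path by a drift of F\"ollmer type \cite{Fo}. Related drifts are used for the CLT in \cite{EMZ}.

Section~\ref{s.proof} concatenates the time ranges and proves Theorem~\ref{t.main}.

We fix $\varpi\in(0,1]$ and a $\varpi$-H\"older function $\varphi$, and write $\|\cdot\|_\varpi$ for the H\"older norm. Lebesgue measure is $m$, its normalised restriction to an interval $J$ is $m_J$, and $\|\cdot\|_{TV}$ is the total variation norm. The values of the constants $C<\infty$ and $\rho<1$ may change from line to line.

\section{Bounds for the Quadratic Family. The Sets $G(K,p)$}\label{s.bounds}

\subsection{Basic Properties}
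Set $v(x)=x(1-x)$. We have $4|x-c|\le|T_a'(x)|=2a|x-c|\le4$, and
\begin{equation}\label{e.mid}
T_b(x')-T_a(x)=T_a'\Bigl(\frac{x+x'}2\Bigr)(x'-x)+(b-a)v(x')\,.
\end{equation}
In particular $|T_a^n(x)-T_b^n(x)|\le4^n|a-b|$. For $a\in\CE$, put
\[
D_j(a)=(T_a^{j-1})'(c_1(a))\,,\qquad \JJ(a)=\sum_{j\ge0}\frac{v(c_j(a))}{D_{j+1}(a)}\,.
\]
We use the following known facts. The first holds for almost every $a\in\CE$, and the others for every $a\in\CE$, with constants depending on $a$.
\begin{itemize}
\item[(F1)] $\inf_{j\ge1}j^2|c_j(a)-c|>0$ \cite[Theorem~B]{AM1}.
\item[(F2)] $\JJ(a)\ne0$. This is transversality \cite[Theorem~3]{Ts2}.
\item[(F3)] Every interval on which $T_a^n$ is monotone has length at most $C\rho^n$ \cite{NvS,NS}.
\item[(F4)] For each neighbourhood of $c$, the points of $I$ which avoid it during $n$ iterates have measure at most $C\rho^n$. See \cite{Mi} and \cite[Chapter~III]{dMvS}.
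\item[(F5)] There are an interval $Y$ with $c$ in its interior, a countable partition (mod $0$) of $Y$ into intervals $Y_i$, and a function $R\colon Y\to\{1,2,\ldots\}$, constant on each $Y_i$, with the following properties. The map $F=T_a^R$ sends each $Y_i$ diffeomorphically onto $Y$, and \eqref{e.tower} below holds for $JF=|F'|$ and normalised Lebesgue measure \cite[\S4]{BLS}.\footnote{For a renormalisable map, one may apply this to the last renormalisation.}
\end{itemize}

\subsection{Towers. Equidistribution of Small Intervals}\label{ss.towers}
Let $(Y,m_Y)$ be a probability space with a countable partition $\{Y_i\}$. Let $F$ map each $Y_i$ bijectively onto $Y$, with Jacobian $JF$, and let $R\ge1$ be integer valued and constant on each $Y_i$. Let $s(y,y')$ be the first time at which the $F$-orbits of $y$ and $y'$ lie in different $Y_i$, and assume it is finite for $y\ne y'$. Suppose that, for some $\beta<1$,
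\begin{equation}\label{e.tower}
\Bigl|\frac{JF(y)}{JF(y')}-1\Bigr|\le C\beta^{s(y,y')}\quad(y,y'\in Y_i)\,,\qquad m_Y(R>n)\le C\rho^n\,.
\end{equation}
The associated \emph{Young tower with exponential tails} is $\Delta=\{(y,j)\mid0\le j<R(y)\}$. The map $f$ sends $(y,j)$ to $(y,j+1)$ if $j<R(y)-1$, and to $(Fy,0)$ otherwise. The space $\CC_\beta(Y)$ consists of the bounded functions with $|u(y)-u(y')|\le C\beta^{s(y,y')}$. The space $\CC_\beta(\Delta)$ consists of the bounded functions satisfying this inequality on each level, with a common constant. Both carry their natural norms $\|\cdot\|_\beta$.

The following facts are standard \cite{AD,Yo}. There is an $F$-invariant probability measure $\mu_Y$ with $\log(d\mu_Y/dm_Y)\in\CC_\beta(Y)$. Its transfer operator is $Pu(y)=\sum_ig(y_i)u(y_i)$, where $y_i\in Y_i$ is the preimage of $y$, and
\begin{equation}\label{e.g}
g(y_i)\le Cm_Y(Y_i)\,,\qquad|g(y_i)-g(y_i')|\le Cm_Y(Y_i)\beta^{s(y,y')}\,.
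\end{equation}
If $u\in\CC_\beta(Y)$ has mean zero, then $\|P^nu\|_\beta\le C\rho^n\|u\|_\beta$. The normalised product $\mu_\Delta$ of $\mu_Y$ and counting measure is $f$-invariant. If the values of $R$ have greatest common divisor $1$, then\footnote{The dependence on the norms follows from \cite[Theorem~3]{Yo} by the uniform boundedness principle.}
\begin{equation}\label{e.young}
|\Cov_{\mu_\Delta}(u_1,u_2\circ f^n)|\le C\rho^n\|u_1\|_\beta\|u_2\|_\infty\,.
\end{equation}

For the tower given by (F5), put $\pi(y,j)=T_a^j(y)$, so that $\pi_*\mu_\Delta=\mu_a$. By (F3), the $k$-cylinders of $F$ have length at most $C\rho^k$, and $|\pi(y,j)-\pi(y',j)|\le C\rho^{s(y,y')}$. After increasing $\beta$, we thus have $\|u\circ\pi\|_\beta\le C\|u\|_\varpi$.

\begin{lemma}[Equidistribution and Decorrelation]\label{l.mix}
Let $a\in\CE$. There are $p\ge1$, $r>0$, $C$, $\rho<1$ and a $T_a^p$-invariant probability measure $\mu_a^0$ with $\mu_a=p^{-1}\sum_{i<p}(T_a^i)_*\mu_a^0$ such that
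\begin{align}
\|(T_a^{pn})_*m_J-\mu_a^0\|_{TV}&\le C|J|^{-1}\rho^n\quad\text{for all intervals }J\subset[c-r,c+r]\,,\label{e.equi}\\
|\Cov_{\mu_a^0}(u_1,u_2\circ T_a^{pn})|&\le C\rho^n\|u_1\|_\varpi\|u_2\|_\infty\,.\label{e.decor}
\end{align}
\end{lemma}

\begin{proof}
Let $p$ be the greatest common divisor of the values of $R$. The levels divisible by $p$ form a tower for $f^p$ with height $R/p$, to which \eqref{e.young} applies. Let $\mu^0$ be its invariant measure, and put $\mu_a^0=\pi_*\mu^0$. This gives \eqref{e.decor}.

Choose $r$ with $[c-r,c+r]\subset Y$. Let $J_k$ be the union of the $k$-cylinders contained in $J$, so that $m(J\setminus J_k)\le C\rho^k$. The density of $m|_{J_k}$, placed on level zero, with respect to $\mu^0$ has norm at most $C\beta^{-k}$. Hence \eqref{e.young} bounds the left-hand side of \eqref{e.equi} by $C|J|^{-1}(\rho^k+\beta^{-k}\rho^n)$. Take $k$ to be the integer part of a small multiple of $n$.
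\end{proof}

The next lemma couples orbits up to a shift of time, in the spirit of \cite{Ko1}.

\begin{lemma}[Arbitrary Intervals]\label{l.shift}
Let $a\in\CE$. There is $C$ with the following property. For each $N\ge2$ and each interval $J\subset I$ with $|J|\ge1/N$, one can couple $z$ with law $m_J$ and $x$ with law $\mu_a$ so that, with probability at least $1-C/N$, we have $x=T_a^j(z)$ for some $j\le C\log N$.
\end{lemma}

\begin{proof}
By (F4), there is $n_0\le C\log N$ such that the set $E$ of points avoiding $(c-r/2,c+r/2)$ at all times $j<n_0$ has measure at most $N^{-2}$. Cut $J$ into intervals $J'$ with lengths between $\zeta/2$ and $\zeta=r4^{-n_0}/(4Nn_0)$. Those contained in $E$ have total $m_J$-measure at most $1/N$.

Any other $J'$ contains a point whose first entry time $j$ to $(c-r/2,c+r/2)$ is less than $n_0$. Since $|T_a^iJ'|\le r/(4Nn_0)$ for $i\le j$, we have $T_a^jJ'\subset[c-r,c+r]$, and the earlier images are at distance at least $r/4$ from $c$. So $T_a^j$ has distortion at most $e^{1/N}$ on $J'$, and $|T_a^jJ'|\ge r^{n_0}\zeta/2\ge N^{-C}$. By \eqref{e.equi}, the measure $(T_a^{j+pn})_*m_{J'}$ is within $C/N$ of $\mu_a^0$ for some $n\le C\log N$. Use a maximal coupling, and then iterate $i$ more times, with $i$ independent and uniform in $\{0,\ldots,p-1\}$.
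\end{proof}

\subsection{The Sets $G(K,p)$. H\"older Regularity of Mean and Variance}
For integers $K\ge2$ and $p\ge1$, put $\lambda=1+1/K$. Let $G(K,p)$ be the set of $a\in\CE$ with $a\le4-1/K$ such that:
\begin{itemize}
\item $|\JJ(a)|\ge1/K$, and for all $j\ge1$ we have $|D_j(a)|\ge\lambda^j/K$ and $|c_j(a)-c|\ge1/(Kj^2)$;
\item (F3) and Lemma~\ref{l.mix} hold with this $p$ and with $C=K$, $\rho=1/\lambda$, $r=1/K$.
\end{itemize}
These sets increase with $K$, and together they cover almost all of $\CE$. Until the end of Section~\ref{s.switch}, $G$ is an arbitrary nonempty subset of some $G(K,p)$. It need not be measurable. Constants depend only on $K$, $p$, $\varpi$ and $\varphi$. For $a\in G$, the postcritical orbit lies in $[c_2(a),c_1(a)]\subset[1/(4K),1-1/(4K)]$.

The truncation of the correlation series in the next proof follows \cite[\S2.5]{ABP}.

\begin{lemma}[Regularity of Mean and Variance]\label{l.holder}
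There is $\theta>0$ such that
\[
\Bigl|\int\varphi\,d\mu_a-\int\varphi\,d\mu_b\Bigr|+|\sigma_a-\sigma_b|\le C|a-b|^\theta\,,\qquad\forall a,b\in G\,.
\]
\end{lemma}

\begin{proof}
Put $\Psi_a=\sum_{i<p}\varphi\circ T_a^i$. Then $p\int\varphi\,d\mu_a=\int\Psi_a\,d\mu_a^0$, and
\[
p\sigma_a^2=\Cov_{\mu_a^0}(\Psi_a,\Psi_a)+2\sum_{j\ge1}\Cov_{\mu_a^0}(\Psi_a,\Psi_a\circ T_a^{pj})\,.
\]
By \eqref{e.decor}, the terms with $j>n$ contribute $O(\lambda^{-n})$. Let $J=[c-1/K,c+1/K]$. By \eqref{e.equi}, the $\mu_a^0$-integrals of $\Psi_a$ and of $\Psi_a\cdot\Psi_a\circ T_a^{pj}$, $j\le n$, change by $O(\lambda^{-n})$ when $\mu_a^0$ is replaced by $(T_a^{pn})_*m_J$. They then become $m_J$-integrals involving at most $3pn$ iterates. Hence the means, and the variances, at $a$ and $b$ differ by at most
\[
Cn\bigl(\lambda^{-n}+(4^{3pn}|a-b|)^\varpi\bigr)\,.
\]
Choose $n\ge1$ with $4^{3pn}$ comparable to $|a-b|^{-1/2}$, and use $|\sigma_a-\sigma_b|^2\le|\sigma_a^2-\sigma_b^2|$.
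\end{proof}

\subsection{Distortion along the Critical Orbit}
Put $D_t^*(a)=\max_{1\le j\le t}|D_j(a)|$.

\begin{lemma}[Small Loss of Derivative]\label{l.loss}
Let $a\in G$ and $t\ge2$. Then $|D_j(a)/D_i(a)|\ge e^{-C(\log t)^2}$ for $1\le i\le j\le t$. Moreover, any $n\le t$ with $|D_n(a)|=D_t^*(a)$ satisfies $n\ge t-C\log t$.
\end{lemma}

\begin{proof}
Put $\delta=1/(Kt^2)$. By continuity, there is an interval $U\ni c_i(a)$ with $\max_{0\le l\le j-i}|T_a^lU|=\delta/(2t)$. All these images are at distance at least $\delta/2$ from $c$. So $T_a^{j-i}$ is monotone on $U$, and for $l\le j-i$ the ratio $|T_a^lU|/|U|$ agrees with $|D_{i+l}/D_i|$ up to a factor $e$. By (F3),
\begin{equation}\label{e.shrink}
|T_a^lU|\le K\lambda^{-(j-i-l)}\,.
\end{equation}
If $l$ maximises $|T_a^lU|$, then $|D_{i+l}|\ge|D_i|/e$, and \eqref{e.shrink} gives $j-i-l\le C\log t$. Each remaining iterate has derivative at least $\delta$ in modulus. This proves the first claim. For the second, take $i=1$ and $j=t$. Then $|T_a^{n-1}U|\ge e^{-2}\delta/(2t)$, and \eqref{e.shrink} applies again.
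\end{proof}

The following is a variant of the distortion estimates in \cite{Ts1}.

\begin{lemma}[Linearisation in the Parameter]\label{l.lin}
Let $t$ be large, $1\le n\le t$, $a\in G$, $b\in[2,4]$ and $\epsilon\le t^{-4}$. If $|c_j(b)-c_j(a)|\le\epsilon$ for $1\le j<n$, then $D_j(b)/D_j(a)=1+O(\epsilon t^3)$ for $j\le n$, and
\begin{equation}\label{e.lin}
c_n(b)-c_n(a)=(b-a)D_n(a)\bigl(\JJ(a)+O(\epsilon t^3+\lambda^{-n})\bigr)\,.
\end{equation}
Consequently, if $|b-a|D_t^*(a)\le t^{-5}$, then $|c_j(b)-c_j(a)|\le C|b-a|D_t^*(a)$ for all $j\le t$.
\end{lemma}

\begin{proof}
Let $\bar c_i$ be the midpoint of $c_i(a)$ and $c_i(b)$, and put $\bar D_j=\prod_{i=1}^{j-1}T_a'(\bar c_i)$. For $1\le i<n$, both $T_a'(\bar c_i)$ and $T_b'(c_i(b))$ equal $T_a'(c_i(a))(1+O(\epsilon t^2))$. Here we use $|b-a|=4|c_1(b)-c_1(a)|$. So both $\bar D_j$ and $D_j(b)$ equal $D_j(a)(1+O(\epsilon t^3))$ for $j\le n$. Iterating \eqref{e.mid} gives
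\[
c_n(b)-c_n(a)=(b-a)\bar D_n\sum_{j=0}^{n-1}\frac{v(c_j(b))}{\bar D_{j+1}}\,,
\]
and \eqref{e.lin} follows from the exponential growth of $D_j(a)$. The last claim follows by induction on $j$, using \eqref{e.lin} with $\epsilon=t^{-4}$.
\end{proof}

\section{From the Parameter to the Phase Space between Times $t$ and $t^2$}\label{s.switch}

Fix an integer $A\ge10/\varpi$. Put $t_k=2^{2^k}$ for $k\ge k_0$, where $k_0$ is large. Let $\PP_k$ be the family of maximal half-open dyadic intervals $\omega$ which contain a point $a_\omega\in G$ with
\[
|\omega|\,D_{t_k}^*(a_\omega)\le t_k^{-A}\,.
\]
We fix such a point for each $\omega$. By maximality, the left-hand side exceeds $t_k^{-A}/2$. The family $\PP_k$ is finite and disjoint, and it covers $G$. Each element of $\PP_{k+1}$ lies in an element $\omega$ of $\PP_k$, and is called a \emph{child} of $\omega$.

For $\omega\in\PP_k$, choose $n_\omega\le t_k$ with $|D_{n_\omega}(a_\omega)|=D^*_{t_k}(a_\omega)$, and put $\Lambda_\omega=\JJ(a_\omega)D_{n_\omega}(a_\omega)$. The definition of $G$ and Lemmas~\ref{l.loss} and~\ref{l.lin} give
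\begin{gather}
t_k-C\log t_k\le n_\omega\le t_k\,,\qquad|\omega|\le\lambda^{-t_k}\,,\qquad C^{-1}\le t_k^A|\Lambda_\omega||\omega|\le C\,,\label{e.sizes}\\
|c_j(b)-c_j(a_\omega)|\le Ct_k^{-A}\,,\qquad\forall b\in\omega\,,\ \forall j\le t_k\,.\label{e.close}
\end{gather}
Let $J_\omega\subset I$ be the interval concentric with $c_{n_\omega}(a_\omega)+\Lambda_\omega(\omega-a_\omega)$ and $1+1/t_k$ times as long.

\begin{proposition}[Almost Measure Preserving Switch]\label{p.switch}
Let $\omega\in\PP_k$. There are pairwise disjoint intervals $J(\omega')\subset J_\omega$, indexed by the children $\omega'$ of $\omega$, such that
\begin{equation}\label{e.ratio}
\frac{|J(\omega')|}{|J_\omega|}=\frac{t_k-1}{t_k+1}\cdot\frac{|\omega'|}{|\omega|}\,,
\end{equation}
and such that, for all $z\in J(\omega')$ and $b\in\omega'$,
\begin{equation}\label{e.shadow}
|T_{a_\omega}^j(z)-c_{n_\omega+j}(b)|\le Ct_{k+1}^{-A}\,,\qquad0\le j\le n_{\omega'}-n_\omega\,.
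\end{equation}
\end{proposition}

\begin{proof}
Write $t=t_k$, $t'=t^2$, $a=a_\omega$ and $n=n_\omega$. For a child $\omega'$, write $b=a_{\omega'}$ and $n'=n_{\omega'}$. By \eqref{e.close} and Lemma~\ref{l.lin}, comparing the series for $\JJ$ term by term, we have
\begin{equation}\label{e.step1}
\begin{gathered}
D_n(b)=D_n(a)(1+O(t^{-2}))\,,\qquad\JJ(b)=\JJ(a)(1+O(t^{-2}))\,,\\
c_n(b)=c_n(a)+\Lambda_\omega(b-a)(1+O(t^{-2}))\,.
\end{gathered}
\end{equation}

\emph{Step 1: Shadowing.} We construct a $T_a$-orbit $y_n,\ldots,y_{n'}$ such that $e_j=y_j-c_j(b)$ satisfies $|e_j|\le\lambda^{-t/2}$. Start from $y_{n'}=c_{n'}(b)$, and suppose that $y_{j+1},\ldots,y_{n'}$ have been found. We have $|c_j(b)-c|\ge1/(Kt^4)$ and $|T_a(c_j(b))-y_{j+1}|\le2\lambda^{-t/2}$. So $y_{j+1}$ has a $T_a$-preimage $y_j$ with $|e_j|\le Ct^4\lambda^{-t/2}$. By \eqref{e.mid}, for $j\le i<n'$,
\[
e_{i+1}=T_b'(c_i(b))\bigl(1+O(t^8\lambda^{-t/2})\bigr)e_i+(a-b)v(y_i)\,.
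\]
Solve this recursion backwards from $e_{n'}=0$, and apply Lemma~\ref{l.loss} to $b$ and $t'$. We get
\[
|e_j|\le|a-b|\sum_{i=j}^{n'-1}\Bigl|\frac{D_j(b)}{D_{i+1}(b)}\Bigr|\le\lambda^{-t}t^2e^{C(\log t)^2}\le\lambda^{-t/2}\,,
\]
which completes the induction.

Put $y=y_n$. For $j\le n'-n$, the derivative $(T_a^j)'(y)$ equals $D_{n+j}(b)/D_n(b)$ up to a factor $1+O(t^6\lambda^{-t/2})$. With \eqref{e.step1}, this gives
\begin{equation}\label{e.jac}
\Lambda_\omega(T_a^j)'(y)=\JJ(b)D_{n+j}(b)(1+O(t^{-2}))\,.
\end{equation}

\emph{Step 2: The intervals.} Let the \emph{core} of $\omega'$ be the concentric interval of length $(1-1/t)|\omega'|$. Define
\[
J(\omega')=\{y+\Lambda_\omega(b'-b)\mid b'\text{ in the core of }\omega'\}\,.
\]
Then \eqref{e.ratio} holds. By \eqref{e.sizes} and \eqref{e.step1}, the point $z=y+\Lambda_\omega(b'-b)$ is within $Ct^{-2}|\Lambda_\omega||\omega|$ of $c_n(a)+\Lambda_\omega(b'-a)$. Hence $J(\omega')\subset J_\omega$.

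By \eqref{e.jac}, we have $|z-y||(T_a^j)'(y)|\le C(t')^{-A}$ for $j\le n'-n$, while $|T_a^j(y)-c|\ge(t')^{-2}/C$. So \eqref{e.mid} gives, by induction on $j$,
\[
T_a^j(z)-T_a^j(y)=(z-y)(T_a^j)'(y)\bigl(1+O((t')^{3-A})\bigr)\,.
\]
Therefore, for $0\le j\le n'-n$,
\begin{equation}\label{e.key}
T_a^j(z)-c_{n+j}(b)=\JJ(b)D_{n+j}(b)(b'-b)(1+O(t^{-2}))+O(\lambda^{-t/2})\,.
\end{equation}
The right-hand side is $O((t')^{-A})$. Together with \eqref{e.close} for $\omega'$, this proves \eqref{e.shadow}.

\emph{Step 3: Disjointness.} Suppose that $z\in J(\omega_1)\cap J(\omega_2)$ for distinct children $\omega_1,\omega_2$. Put $b_i=a_{\omega_i}$ and $n_i=n_{\omega_i}$, and assume $n_1\le n_2$. Let $b_i'$ be the point of the core of $\omega_i$ which corresponds to $z$.

By \eqref{e.close} for $j\le n$, and by \eqref{e.shadow} for $n\le j\le n_1$, we have $|c_j(b_2)-c_j(b_1)|\le Ct^{-A}\le C(t')^{-5}$. So Lemma~\ref{l.lin} applies to $b_1$, $b_2$ and $t'$. Using also \eqref{e.step1}, we obtain
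\begin{align}
\JJ(b_2)D_{n_1}(b_2)&=\Lambda_{\omega_1}(1+O(t^{-2}))\,,\nonumber\\
c_{n_1}(b_2)-c_{n_1}(b_1)&=\Lambda_{\omega_1}(b_2-b_1)(1+O(t^{-2}))\,.\label{e.two}
\end{align}
The left-hand side of \eqref{e.two} is $O((t')^{-A})$ by \eqref{e.shadow}. Hence $|b_2-b_1|\le C|\omega_1|$.

Now subtract the two instances of \eqref{e.key} with $n+j=n_1$. Since $\lambda^{-t/2}\le t^{-2}|\Lambda_{\omega_1}||\omega_1|$, we find
\[
c_{n_1}(b_2)-c_{n_1}(b_1)=\Lambda_{\omega_1}\bigl[(b_1'-b_1)-(b_2'-b_2)+O(t^{-2}(|\omega_1|+|\omega_2|))\bigr]\,.
\]
Comparison with \eqref{e.two} yields $|b_1'-b_2'|\le Ct^{-2}(|\omega_1|+|\omega_2|)$. But the two cores are at distance at least $(|\omega_1|+|\omega_2|)/(2t)$. For large $k_0$ this is a contradiction.
\end{proof}

\section{A Logarithmic Embedding for Martingales. Proof of Theorem~\ref{t.tower}}\label{s.mart}

In the following statement, the clock $V_k$ need be neither predictable nor increasing. This freedom allows us to absorb the fluctuations of the conditional variance.

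\begin{theorem}[Logarithmic Embedding]\label{t.mart}
For all $\alpha>0$ and $\Gamma\ge1$ there is $C$ with the following property. Let $N\ge2$, and let $(M_k,V_k)_{0\le k\le N}$ be adapted to a filtration $(\FF_k)$, with $M_0=V_0=0$. Suppose that $\xi_k=M_{k+1}-M_k$ and $\tau_k=V_{k+1}-V_k$ satisfy
\[
\bE(\xi_k\mid\FF_k)=\bE(\xi_k^2-\tau_k\mid\FF_k)=0\,,\qquad\bE\bigl(e^{\alpha(|\xi_k|+|\tau_k|)}\mid\FF_k\bigr)\le\Gamma\,,
\]
and that $\bP(\max_k|V_k-k|>\Gamma\log N)\le\Gamma/N$. Then there is a standard Brownian motion $W$, independent of $\FF_0$, such that
\[
\bP\Bigl(\max_{k\le N}|M_k-W(k)|>C\log N\Bigr)\le C/N\,.
\]
It is a function of $\FF_N$-measurable data and of auxiliary variables independent of $\FF_N$.
\end{theorem}

We prove this in Section~\ref{ss.embed}, after two lemmas.

\subsection{Absorbing One Increment}

\begin{lemma}[One Step]\label{l.step}
There are $\epsilon>0$, $L_0$ and $C$, depending only on $\alpha$ and $\Gamma$, with the following property. Let $L\ge L_0$, and let $(\xi,\tau)$ be a random vector with
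\[
|\xi|+|\tau|\le L/2\,,\qquad\bE e^{\alpha(|\xi|+|\tau|)}\le\Gamma\,,\qquad|\bE\xi|+|\bE(\xi^2-\tau)|\le\eta\,.
\]
Let $B$ be an independent Brownian motion, and put $X(t)=\xi+B(t-\tau)$ for $t\ge L$. There is a smooth function $b$ on $[0,1/L]\times\mathbb R$, determined by the law of $(\xi,\tau)$, such that
\[
\hat X(t)=X(t)-t\int_t^\infty b\Bigl(\frac1u,\frac{X(u)}u\Bigr)\frac{du}{u^2}\,,\qquad t\ge L\,,
\]
has the law of a standard Brownian motion restricted to $[L,\infty)$. Moreover,
\begin{equation}\label{e.drift}
|b(s,y)|\le C(\eta+s+y^2)\qquad\text{if }|y|\le\epsilon\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $s=1/t$ and $y=x/t$. The ratio at $x$ of the densities of $N(\xi,t-\tau)$ and $N(0,t)$ is
\[
H(s,y)=(1-s\tau)^{-1/2}\exp\frac{2y\xi-y^2\tau-s\xi^2}{2(1-s\tau)}\,.
\]
The function $q=\bE H$ is smooth and positive on $[0,1/L]\times\mathbb R$. Let $b=\partial_yq/q$.

After time $t$, the increments of $X$ are Brownian and independent of $X(t)$. So the law of $X|_{[t,\infty)}$ has density $q(1/t,X(t)/t)$ with respect to that of Brownian motion. Put $Z(s)=sX(1/s)$ and $Z(0)=0$. Time inversion preserves Wiener measure, so the law of $Z|_{[0,s]}$ has density $q(s,Z(s))$ with respect to Wiener measure. Under Wiener measure this density is a martingale, and It\^o's formula gives $dq=qb\,dZ$. By Girsanov's theorem, under the law of $Z$ the process $Z(s)-\int_0^sb(r,Z(r))\,dr$ is a Brownian motion on $[0,1/L]$. Its time inversion is $\hat X$.

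Let $|y|\le\epsilon\le\min\{1,\alpha/4\}$. Since $1-s\tau\ge1/2$, we have $H\le2e^{2\epsilon(|\xi|+|\tau|)}$. The derivatives of $H$ of order at most three are bounded by $H$ times a fixed polynomial in $|\xi|+|\tau|$. So the corresponding derivatives of $q$ are bounded in terms of $\alpha$ and $\Gamma$. Also,
\[
q(0,0)=1\,,\qquad\partial_yq(0,0)=\bE\xi\,,\qquad\partial_y^2q(0,0)=\bE(\xi^2-\tau)\,.
\]
Taylor's formula gives $|\partial_yq|\le C(\eta+s+y^2)$. It also gives $q\ge1/2$, if $\epsilon$ and $1/L_0$ are small.
\end{proof}

The quadratic terms in \eqref{e.drift} will add up to the following quantity.

\begin{lemma}[A Quadratic Functional]\label{l.quad}
Let $W$ be a Brownian motion, and let $N\ge2$ and $L\ge1$ be integers. For integers $t\ge2L$, put
\[
Q(t)=\sum_k(t-k)\int_t^\infty\frac{(W(u)-W(k+2L))^2}{(u-k)^4}\,du\,,
\]
where $k$ runs over $0\le k\le\min\{N-1,t-2L\}$. There is an absolute constant $C$ such that $\bP(\sup_tQ(t)>C\log N)\le C/N$.
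\end{lemma}

\begin{proof}
We have $Q(t)\le2Q^-+2Q^+$, where
\[
Q^-=\sum_k\frac{(W(t)-W(k+2L))^2}{(t-k)^2}\,,\qquad
Q^+=\sum_k(t-k)\int_0^\infty\frac{(W(t+w)-W(t))^2}{(w+t-k)^4}\,dw\,.
\]
Put $h=\sum_k(t-k)^{-1}\le2\log N$ and $\theta=\min\{1,h\}$. Each of $Q^\pm$ has the form $\int B(w)^2\,d\zeta(w)$, for a Brownian motion $B$ and a measure $\zeta$ on $[0,\infty)$. In both cases,
\[
\int w\,d\zeta(w)\le h\,,\qquad\zeta([w,\infty))\le\sum_{i\ge1}(w+i)^{-2}\le1/w\quad\text{for }Q^+\,,
\]
and $\zeta([w,\infty))\le\sum_{i\ge w+2}i^{-2}\le1/w$ for $Q^-$. Hence $\zeta([w,\infty))\le\theta/w$.

This implies Hardy's inequality $\int\psi^2\,d\zeta\le4\theta\int(\psi')^2\,dr$ for $\psi(0)=0$. Indeed, integrate $\psi(w)^2\le2\sqrt w\int_0^w\psi'(r)^2\sqrt r\,dr$, and use $\int_{w\ge r}\sqrt w\,d\zeta\le2\theta/\sqrt r$. So $Q^\pm$ has the law of $\sum\gamma_iZ_i^2$, with independent standard Gaussians $Z_i$, where $0\le\gamma_i\le4\theta$ and $\sum\gamma_i\le h$. Therefore
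\[
\bE e^{Q^\pm/(16\theta)}=\prod_i\Bigl(1-\frac{\gamma_i}{8\theta}\Bigr)^{-1/2}\le e^{h/(8\theta)}\,,\qquad\bP(Q^\pm>68\log N)\le N^{-4/\theta}\,.
\]
Since $\theta\le\min\{1,2N/t\}$, the sum of these probabilities over $t$ is $O(N^{-3})$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.mart}}\label{ss.embed}
Put $\ell=\log N$ and $L=\lceil\kappa\ell\rceil$, where $\kappa=\kappa(\alpha,\Gamma)\ge\Gamma$ is large. Until the last line of the proof, the constants $C$ do not depend on $\kappa$.

Replace $(\xi_k,\tau_k)$ by $(0,0)$ whenever $|\xi_k|+|\tau_k|>L/2$, keeping the same notation. This alters the process with probability at most $N\Gamma e^{-\alpha L/2}\le\Gamma/N$. The conditional law of $(\xi_k,\tau_k)$ given $\FF_k$ now satisfies the hypotheses of Lemma~\ref{l.step}, with $\eta=Ce^{-\alpha L/4}\le C/N$. Let $b_k$ be the resulting $\FF_k$-measurable function.

\emph{Construction.} We define Brownian motions $B_N,\ldots,B_0$, with $B_k$ independent of $\FF_k$. Take $B_N$ independent of $\FF_N$. Given $B_{k+1}$, put
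\[
X_k(t)=\xi_k+B_{k+1}(t-\tau_k)\,,\qquad t\ge L\,,
\]
and let $B_k=\hat X_k$ on $[L,\infty)$, using $b_k$. Extend $B_k$ to $[0,L]$ by a new independent Brownian bridge. Lemma~\ref{l.step}, applied conditionally on $\FF_k$, shows that $B_k$ is a Brownian motion independent of $\FF_k$. Put
\[
W=B_0\,,\qquad U_k(t)=M_k+B_k(t-V_k)\quad(t\ge V_k)\,.
\]
Then $U_0=W$. For $t\ge V_k+L$ we have $U_{k+1}(t)=M_k+X_k(t-V_k)$, and so
\begin{equation}\label{e.diff}
U_{k+1}(t)-U_k(t)=(t-V_k)\int_t^\infty b_k\Bigl(\frac1{u-V_k},\frac{U_{k+1}(u)-M_k}{u-V_k}\Bigr)\frac{du}{(u-V_k)^2}\,.
\end{equation}

\emph{The good event.} With probability at least $1-C/N$, no increment was altered and the following hold for all $k$:
\begin{itemize}
\item[(a)] $|V_k-k|\le L$;
\item[(b)] $|X_k(t)|\le\epsilon t$ for all $t\ge L$;
\item[(c)] $\sup_{t\le3L}|B_k(t)|\le4\sqrt{L\ell}$ and $|W(k+2L)-W(k)|\le4\sqrt{L\ell}$;
\item[(d)] $\sup_tQ(t)\le C\ell$.
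\end{itemize}
Here (a) comes from the hypothesis on $V_k$, (c) from Gaussian tail bounds, and (d) from Lemma~\ref{l.quad}. Property (b) holds if $|\xi_k|\le\epsilon L/4$ and $|B_{k+1}(u)|\le\epsilon u/2$ for all $u\ge L/2$. By time inversion, this fails with probability at most $\Gamma e^{-\alpha\epsilon L/4}+2e^{-\epsilon^2L/16}\le CN^{-2}$. We now work on the good event.

\emph{Summing the displacements.} Let $u\ge t\ge k+2L$. By (a), we have $u-V_k\ge L$, and $u-V_k$ is within a factor $2$ of $u-k$. By (b), we may insert \eqref{e.drift} in \eqref{e.diff}. This gives $|U_{k+1}(t)-U_k(t)|\le C$, and more precisely
\begin{equation}\label{e.disp}
|U_{k+1}(t)-U_k(t)|\le\frac CN+\frac C{t-k}+C(t-k)\int_t^\infty\frac{(U_{k+1}(u)-M_k)^2}{(u-k)^4}\,du\,.
\end{equation}
Put
\[
\delta_n=\max_{k\le n}\ \sup_{t\ge k+2L}|U_k(t)-W(t)|\,,
\]
so that $\delta_0=0$. Let $k<n$ and $u\ge k+2L$. Compare $U_{k+1}(u)$ with $U_k(u)$, then $U_k$ with $W$ at the times $u$ and $k+2L$, and finally $U_k(k+2L)$ with $M_k$ using (c). We get
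\[
|U_{k+1}(u)-M_k|\le|W(u)-W(k+2L)|+2\delta_{n-1}+C\sqrt{L\ell}\,.
\]
Fix $t\ge n+2L$ and sum \eqref{e.disp} over $k<n$. Since $\sum_k(t-k)^{-1}\le C\ell$ and $\sum_k(t-k)^{-2}\le1/L$, we obtain
\[
|U_n(t)-W(t)|\le C\ell+C\,\frac{\delta_{n-1}^2+L\ell}L+CQ(\lfloor t\rfloor)\,.
\]
By (d), there is therefore $C_1$, independent of $\kappa$, such that
\[
\delta_n\le\max\Bigl\{\delta_{n-1},\ C_1\ell+\frac{C_1\delta_{n-1}^2}{\kappa\ell}\Bigr\}\,.
\]
Choose $\kappa\ge4C_1^2$. By induction, $\delta_n\le2C_1\ell$ for all $n\le N$. Finally, by (c),
\begin{align*}
|M_k-W(k)|&\le|M_k-U_k(k+2L)|+\delta_N+|W(k+2L)-W(k)|\\
&\le2C_1\ell+8\sqrt{L\ell}\le C\log N\,.\tag*{\qed}
\end{align*}

\subsection{Proof of Theorem~\ref{t.tower}}
We use the primary and secondary martingale--coboundary decompositions of Korepanov, Kosloff and Melbourne \cite{KKM}, and give the form needed here.

Let $u$ have mean zero for $\mu_Y$, and suppose that $|u|\le CR^2$ and $|u(y)-u(y')|\le CR(y)^2\beta^{s(y,y')}$ on each $Y_i$. Then $Pu\in\CC_\beta(Y)$, by \eqref{e.g} and the exponential tails. So $\chi=\sum_{n\ge1}P^nu$ belongs to $\CC_\beta(Y)$, and $P(u+\chi-\chi\circ F)=0$.

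Apply this to $\Phi(y)=\sum_{j<R(y)}\phi(y,j)$. We get $\chi_1$ such that $d=\Phi+\chi_1-\chi_1\circ F$ satisfies $Pd=0$. Moreover, $|d|\le CR$ and $|d(y)-d(y')|\le CR(y)\beta^{s(y,y')}$ on each $Y_i$. Put $\sigma^2=\int d^2\,d\mu_Y/\int R\,d\mu_Y$, and apply the same observation to $d^2-\sigma^2R$. We get $\chi_2$ such that $e=\sigma^2R-\chi_2+\chi_2\circ F$ satisfies $P(d^2-e)=0$ and $|e|\le CR$.

Define $\xi$ and $\tau$ on $\Delta$ to be $d(y)$ and $e(y)$ at the points $(y,R(y)-1)$, and zero elsewhere. By \eqref{e.g}, for small $\alpha>0$ the transfer operator $P_\Delta$ of $(f,\mu_\Delta)$ satisfies
\begin{equation}\label{e.PD}
P_\Delta\xi=P_\Delta(\xi^2-\tau)=0\,,\qquad P_\Delta e^{\alpha(|\xi|+|\tau|)}\le C\,.
\end{equation}
Put $\psi_1(y,j)=\chi_1(y)+\sum_{i<j}\phi(y,i)$ and $\psi_2(y,j)=-\chi_2(y)+j\sigma^2$. Then
\[
\phi=\xi+\psi_1\circ f-\psi_1\,,\qquad\sigma^2=\tau+\psi_2\circ f-\psi_2\,.
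\]
As $|\psi_i(y,j)|\le C(1+j)$, both functions have an exponential moment. By invariance,
\begin{equation}\label{e.psi}
\mu_\Delta\Bigl(\max_{j\le N}\,(|\psi_1|+|\psi_2|)\circ f^j>C\log N\Bigr)\le C/N\,.
\end{equation}
The functions $\xi\circ f^j$ are orthogonal, so $n^{-1}\int\phi_n^2\,d\mu_\Delta\to\int\xi^2\,d\mu_\Delta=\sigma^2$.

If $\sigma=0$, then $\xi=0$, and (i) follows from \eqref{e.psi} with an independent $W$. Otherwise, scale $\phi$ so that $\sigma=1$. Let $\FF_k$ be generated by $f^{N-k}$, and put $\xi_k=\xi\circ f^{N-k-1}$ and $\tau_k=\tau\circ f^{N-k-1}$. By \eqref{e.PD} and \eqref{e.psi}, Theorem~\ref{t.mart} applies with constants independent of $N$. Let $W_0$ be the Brownian motion it provides. Since
\[
\phi_n=M_N-M_{N-n}+\psi_1\circ f^n-\psi_1\,,
\]
claim (i) holds for $W(t)=W_0(N)-W_0(N-t)$, $0\le t\le N$. Note that this $W$ is independent of $f^N$.

For (ii), apply (i) to the point $f^{t_k}(x)$ with $N=t_{k+1}-t_k$, where $t_k=2^{2^k}$, using independent auxiliary variables for different $k$. The resulting Brownian piece is independent of $f^{t_{k+1}}(x)$ and of the later auxiliary variables. These determine all later pieces. So the pieces are independent, and their concatenation, preceded by an independent initial piece, is a Brownian motion. By the Borel--Cantelli lemma, the error on the $k$th piece is almost surely at most $C\log t_k$ for large $k$. Since $\sum_{i\le k}\log t_i\le2\log t_k$, claim (ii) follows.\qed

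\section{Proof of Theorem~\ref{t.main} via Concatenation and Exact Coupling}\label{s.proof}

\subsection{Starting from a Small Interval}

\begin{corollary}\label{c.small}
For each $a\in\CE$ there is $C(a)$ with the following property. For each $N\ge2$ and each interval $J\subset I$ with $|J|\ge1/N$, one can couple $z$ with law $m_J$ and a Brownian motion $B$ so that, with probability at least $1-C(a)/N$,
\begin{equation}\label{e.small}
\Bigl|\sum_{j<n}\tilde\varphi_a(T_a^j(z))-\sigma_aB(n)\Bigr|\le C(a)\log N\,,\qquad\forall n\le N\,.
\end{equation}
\end{corollary}

\begin{proof}
Theorem~\ref{t.tower}(i), applied to $\tilde\varphi_a\circ\pi$, gives such a coupling for a point $x$ with law $\mu_a$. Glue it along $x$ to the coupling of Lemma~\ref{l.shift}. If $x=T_a^j(z)$, the Birkhoff sums of $x$ and $z$ differ by at most $2j\sup|\tilde\varphi_a|$.
\end{proof}

Let $G$ be the set of $a\in G(K,p)$ for which one can take $C(a)=K$. As $K$ and $p$ vary, these countably many sets cover almost all of $\CE$. We fix a nonempty one and use the notation of Section~\ref{s.switch}.

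\subsection{Concatenation of the Blocks}
For $\omega\in\PP_k$, apply Corollary~\ref{c.small} to $a_\omega$ and $J_\omega$, with $N=t_k^{A+1}$. This is allowed by \eqref{e.sizes}. Restrict $B$ to $[0,t_{k+1}-t_k]$, and let $\bQ_\omega$ be the law of $(z,B)$. Call $(z,B)$ \emph{bad} if $\sup|B|>t_{k+1}$, or if the inequality in \eqref{e.small} fails for some $n\le t_{k+1}-t_k$. Then $\bQ_\omega(\text{bad})\le C/t_k$.

For a child $\omega'$ of $\omega$, let $\bQ^{\omega'}$ be $\bQ_\omega$ conditioned on $z\in J(\omega')$. The intervals $J(\omega')$ are disjoint, so \eqref{e.ratio} gives
\begin{equation}\label{e.dom}
\sum_{\omega'\subset\omega}|\omega'|\,\bQ^{\omega'}\le(1+3/t_k)\,|\omega|\,\bQ_\omega\,.
\end{equation}

Consider the Borel set $\hat G=\bigcap_k\bigcup_{\omega\in\PP_k}\omega$, which contains $G$. For $a\in\hat G$, let $\omega_k(a)$ be the element of $\PP_k$ containing $a$. Draw independent pairs $(z_k,B_k)$, $k\ge k_0$, with laws $\bQ^{\omega_{k+1}(a)}$. Define a continuous path $w$ by taking an independent Brownian motion on $[0,t_{k_0}]$ and setting
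\[
w(t_k+u)=w(t_k)+B_k(u)\,,\qquad0\le u\le t_{k+1}-t_k\,.
\]
Let $\Pi_a$ be the law of $w$. It is a Borel function of $a$. Write $\bW$ for Wiener measure.

\begin{lemma}\label{l.concat}
We have $\int_{\hat G}\Pi_a\,da\le C\bW$. For all $a\in G$ outside a Lebesgue null set,
\begin{equation}\label{e.w}
S_n(a)=\sigma_aw(n)+O(\log n)\qquad\text{for $\Pi_a$-almost every }w\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $E_k$, $k_0\le k<k_1$, be Borel sets of paths on $[0,t_{k+1}-t_k]$. Enlarge $\hat G$ to the union of the elements of $\PP_{k_1}$, and apply \eqref{e.dom} for $k=k_1-1,\ldots,k_0$ in turn. We get
\[
\int_{\hat G}\prod_k\bQ^{\omega_{k+1}(a)}(B\in E_k)\,da\le2\prod_k(1+3/t_k)\,\bW(E_k)\,.
\]
As $\sum1/t_k<\infty$, the first claim follows by the monotone class theorem.

By \eqref{e.dom} again, $\int_{\hat G}\bQ^{\omega_{k+1}(a)}(\text{bad})\,da\le C/t_k$. So for almost every $a\in\hat G$, almost surely only finitely many pairs $(z_k,B_k)$ are bad.

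Let $a\in G$, $\omega=\omega_k(a)$ and $\omega'=\omega_{k+1}(a)$. By Lemma~\ref{l.holder} and \eqref{e.sizes}, the means and the standard deviations at $a$ and $a_\omega$ differ by at most $C\lambda^{-\theta t_k}\le C/t_{k+1}$. With \eqref{e.shadow} and $A\varpi\ge1$, this gives
\[
\bigl|\tilde\varphi_a(c_{n_\omega+j}(a))-\tilde\varphi_{a_\omega}(T_{a_\omega}^j(z_k))\bigr|\le C/t_{k+1}\,,\qquad0\le j\le n_{\omega'}-n_\omega\,.
\]
The times $n_\omega$ and $n_{\omega'}$ are within $C\log t_k$ of $t_k$ and $t_{k+1}$, and the summands are bounded. So, if $(z_k,B_k)$ is not bad,
\[
|S_{t_k+j}(a)-S_{t_k}(a)-\sigma_aB_k(j)|\le C\log t_k\,,\qquad0\le j\le t_{k+1}-t_k\,.
\]
Summing over the blocks and using $\sum_{i\le k}\log t_i\le2\log t_k$ gives \eqref{e.w}.
\end{proof}

\subsection{Correcting the Law of the Path}
The functions $\int\varphi\,d\mu_a$ and $\sigma_a$ are Borel on $\CE$, because $\mu_a$ is the weak limit of $n^{-1}\sum_{j<n}(T_a^j)_*m$. Hence the set of $a\in\hat G\cap\CE$ satisfying \eqref{e.w} is Borel. By Lemma~\ref{l.concat}, these Borel sets cover almost all of $\CE$ as $G$ varies. Enumerate them, and for each $a$ use the law $\Pi_a$ attached to the first one containing $a$.

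Draw $a$ with law $\nu$, and then $w$ with law $\Pi_a$. Then $S_n(a)=\sigma_aw(n)+O(\log n)$ almost surely. If $\bW(E)=0$, then $\Pi_a(E)=0$ for almost every $a$, by Lemma~\ref{l.concat}. So the law of $w$ is absolutely continuous with respect to $\bW$.

We now use Goldstein's theorem \cite{Go}, see also \cite[Chapter~4]{Th}: \emph{two random sequences in a Polish space whose laws agree on the tail $\sigma$-algebra can be coupled so that they coincide from some finite random index on.} Identify a path with its sequence of increments $(w(n+u)-w(n))_{0\le u\le1}$, $n\ge0$. Under $\bW$ these are independent, so every tail event has probability $0$ or $1$. By absolute continuity, it has the same probability for $w$. Hence $w$ can be coupled with a standard Brownian motion $W$ so that $W-w$ is eventually constant. Gluing this coupling to $(a,w)$ along $w$ proves \eqref{e.main}.

\subsection{Optimality of the Error}
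The argument is the classical one of Erd\H os and R\'enyi \cite{ER}. Fix positive rationals $u$ and $r$ with $r<\sqrt{2u}$, and put $l=\lfloor u\log N\rfloor$. The increments of $W$ over the consecutive intervals of length $l$ in $[0,N]$ are independent. Each exceeds $r\log N$ with probability $N^{-r^2/(2u)+o(1)}$. By the Borel--Cantelli lemma, almost surely one of them does so for every large $N$. The corresponding increment of $S_n(a)$ is at most $l\sup|\tilde\varphi_a|$. Therefore, almost surely and for all such $u$ and $r$,
\[
2\limsup_{n\to\infty}\frac{|S_n(a)-\sigma_aW(n)|}{\log n}\ge\sigma_ar-u\sup|\tilde\varphi_a|\,.
\]
Letting $r\to\sqrt{2u}$ and $u\to\sigma_a^2/(2\sup|\tilde\varphi_a|^2)$ gives \eqref{e.lower}. This completes the proof of Theorem~\ref{t.main}.\qed

\end{document}
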